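\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\usepackage[capitalise,noabbrev]{cleveref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\G}{\mathbf G}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{\mathfrak p}
\newcommand{\oo}{\mathfrak o}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\Dis}{\mathfrak D}
\newcommand{\Nm}{\mathrm N}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\abs}[1]{\lvert #1\rvert}
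\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Spherical density and optimal covering\\ for compact simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begingroup
\renewcommand{\thefootnote}{}
\footnotetext{2020 Mathematics Subject Classification: 11F72, 11J83, 22E40.
Keywords: density hypothesis, weight aspect, golden gates.}
\endgroup

\begin{abstract}
Let $U$ be a compact simple Lie group and let $\Gamma$ be a dense
$\p$-arithmetic subgroup arising from a totally definite form. We prove
Sarnak's density hypothesis for $\Gamma$ in the weight aspect, with only a
logarithmic loss. It follows that the $N$ elements of $\Gamma$ in a $\p$-adic
ball cover almost all of $U$ at radius $N^{-1/\dim U}(\log N)^{C}$, which is
optimal up to the logarithm. The results hold in every Dynkin type. The proof
combines a positive kernel in a critical Cartan direction with a count of
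conjugacy classes. It uses no bound towards the Ramanujan conjecture and no
classification of automorphic representations.
\end{abstract}

\section{Introduction}

Let $F$ be a totally real number field and let $\G$ be a simply connected,
absolutely almost simple $F$-group which is compact at every real place.
Choose a real place $v_0$ and a finite place $\p$ at which $\G$ is isotropic.
Put
\[
 U=\G(F_{v_0}),\qquad G=\G(F_\p),\qquad D=\dim U.
\]
For a compact open subgroup $K^\p$ of $\G(\A_f^\p)$, the group
$\Gamma=\G(F)\cap K^\p$ is dense in $U$ and is a cocompact lattice in $G$.
Every simply connected compact simple Lie group occurs as $U$. We give $U$ a
bi-invariant Riemannian distance $d$ and its Haar probability measure. Among
the special maximal compact subgroups of $G$, let $K$ be one of largest
volume. It is hyperspecial when $G$ is unramified.

Let $m(\lambda,\pi)$ be the multiplicity of $V_\lambda\otimes\pi$ in
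$L^2(\Gamma\backslash(U\times G))$. Here $V_\lambda$ has highest weight
$\lambda$, and $\pi$ will always be an irreducible unitary representation of
$G$ with a nonzero $K$-fixed vector. Write $p(\pi)$ for the infimum of the
$p\geq2$ such that its spherical function lies in $L^p(G)$, and set
\[
 M(T,p)=\sum_{\norm\lambda\leq T}\ \sum_{p(\pi)\geq p}
          m(\lambda,\pi)\dim V_\lambda .
\]
Then $M(T,2)\asymp T^D$ and $M(T,\infty)=1$. The density hypothesis in the
weight aspect asks for the interpolated bound
$M(T,p)\ll T^{2D/p+\epsilon}$. We prove it in a sharper form.

\begin{theorem}\label{thm:density}
There is $C>0$ such that, for all $T\geq2$,
\begin{equation}\label{eq:density}
 \sum_{\norm\lambda\leq T}\sum_\pi
 m(\lambda,\pi)\dim V_\lambda\;T^{-2D/p(\pi)}\ll(\log T)^C .
\end{equation}
In particular, $M(T,p)\ll T^{2D/p}(\log T)^C$ uniformly in $p\geq2$.
\end{theorem}

The hypothesis is a substitute for temperedness in the following problem. A
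compact $K$-bi-invariant set $B\subset G$ consisting of $N$ cosets of $K$
contains $O(N)$ elements of $\Gamma$. Balls of radius $\epsilon$ about them
cannot cover most of $U$ unless $N\epsilon^D\gg1$. The optimal covering
problem asks whether this is essentially the only obstruction.

\begin{theorem}\label{thm:cover}
There are $C,\delta>0$ such that, for every such $B$ with $N=\abs{B/K}\geq2$
and every $\epsilon>0$,
\[
 \vol\{u\in U:d(u,\Gamma\cap B)>\epsilon\}
 \ll(\log N)^C(N\epsilon^D)^{-\delta}.
\]
Consequently there is $A$ such that, for $\epsilon=N^{-1/D}(\log N)^A$, this
volume is $O((\log N)^{-2})$. For large $N$, every point of $U$ is then within
$2\epsilon$ of a product of two elements of $\Gamma\cap B$.
\end{theorem}

\begin{corollary}\label{cor:dioph}
Let $\sigma$ be a nontrivial $F$-rational matrix representation of $\G$, and
let $\Gamma_Q=\{\gamma\in\Gamma:\norm{\sigma(\gamma)}_\p\leq Q\}$. There is $A$
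such that, for almost every $u\in U$ and all $Q\geq Q_0(u)$,
\[
 d(u,\Gamma_Q)\leq\abs{\Gamma_Q}^{-1/D}(\log Q)^A .
\]
\end{corollary}

Examples are the spin group of a sum of $n\geq5$ squares over
$\mathbb Z[1/\ell]$, for any prime $\ell$, and the special unitary matrices of
size $n\geq3$ over $\mathbb Z[i,1/\sqrt2]$. Size is measured throughout in
$G$. When the word balls of a gate set have the form $\Gamma\cap B$,
\cref{thm:cover} is the covering condition in the definition of golden gates.
We make no claim about other word metrics, or about algorithms for finding the
approximants.

\subsection*{Relation to previous work}

Density bounds go back to Sarnak and Xue \cite{SX}. The covering problem
originates with Lubotzky, Phillips and Sarnak \cite{LPS} and was developed in
Sarnak's letter \cite{Sar}. Optimal covering was proved for $\mathrm{PU}(2)$
by Parzanchevski and Sarnak \cite{PS} and for $\mathrm{PU}(3)$ by Evra and
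Parzanchevski \cite{EP}, using known cases of the Ramanujan conjecture. Dalal,
Evra and Parzanchevski \cite{DEP} formulated a weight-aspect density hypothesis
for definite unitary groups and reached $\mathrm{PU}(4)$ and $\mathrm{PU}(8)$
through the endoscopic classification. For general groups, the method of
Ghosh, Gorodnik and Nevo \cite{GGN} gives an exponent depending on the
spectral gap. It is optimal when the relevant spectrum is tempered, which
typically fails in higher rank. In the noncompact setting, Assing and Jana
\cite{AJ} proved spectral-aspect density for $\mathrm{GL}_n(\mathbb Z)$.

Our spectral argument follows Lutsko \cite{Lut}. He deduces spherical density
for real groups from a geometric count by placing a positive kernel along the
extreme ray of the Cartan chamber which detects $p(\pi)$, with a lower bound
that is uniform at the spectral walls. We carry this out at $\p$. There the
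lower bound can be obtained from power sums of Satake parameters, a device
also used by Blomer \cite{Blomer}. Golubev and Kamber \cite{GK} proved the
$p$-adic implication from counting to density in the level aspect, and our
passage from density to covering is modeled on their treatment of optimal
lifting.

In \cite{Lut} the geometric count is a hypothesis, and most of our work is to
prove it. Fr\k{a}czyk, Harcos, Maga and Mili\'cevi\'c \cite{FHMM} estimated the
trace formula class by class for forms of $\mathrm{SL}_2$. For general groups,
the bounds on orbital integrals in \cite{ST} and its appendices lose a power of
each prime dividing the discriminant, and we can afford only a constant. For
regular classes, bounds of this strength are closely related to the results of
\cite{CGH} on morphisms with rational singularities. We give a direct argument
which also covers singular classes.

\subsection*{Proof mechanism}

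The number $\vartheta=1-2/p(\pi)$ is a maximum over finitely many extreme rays
of the chamber. Along a ray $H_j$ attaining it, we take a Hecke operator
$\beta$ of $L^2$-norm $O(1)$ whose support has volume about $T^D$. Up to
logarithms, $\beta^**\beta$ acts on $\pi^K$ by at least $T^{D\vartheta}$. Its
support lies below the vector $H_j+\iota H_j$, where $\iota$ is the opposition
involution. Thus only finitely many directions have to be considered, and all
of them are fixed by $\iota$. Our count depends on this symmetry.

We multiply this kernel by a bump function of radius $1/T$ on $U$. Up to
logarithms and a divisor function, a conjugacy class $\cC$ contributes
$T^{D-\dim\cC/2}$ to the trace (\cref{sec:one}). In suitable coordinates the
classes which occur are lattice points in a thin box, and those with a given
centralizer number $O(T^{\dim\cC/2})$ (\cref{sec:count}). The trace is
therefore $O(T^D(\log T)^C)$, and \eqref{eq:density} follows.

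\section{Preliminaries}

\subsection*{Notation}

Implied constants, and the exponent $C$, may depend on the data fixed in the
introduction and may change from line to line. Let $\Sigma$ be the absolute
root system, of rank $r$ and Coxeter number $h$. Its Weyl group is $W$ and its
fundamental weights are $\omega_i$, numbered as in \cite{Bou}. Put
$\rho=\sum\omega_i$ and $\iota=-w_0$. Then $D=r(h+1)$, and the degrees of the
basic $W$-invariants add up to $\abs{\Sigma^+}+r$.

Over a finite extension of $F$, identify $\G$ with a Chevalley group $\cG$
defined over $\mathbb Z$. At each finite place $v$, extend the normalized
absolute value to $\overline F_v$ and choose an embedding of this extension.
Let $\norm g_\omega$ be the operator norm of $g\in\cG(\overline F_v)$ in the
representation of highest weight $\omega$, with respect to a $\cG$-stable
lattice. We abbreviate $\norm g=\norm g_\rho$. By the Cartan decomposition,
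$\norm g=\prod_i\norm g_{\omega_i}$.

\subsection{Spherical parameters and the \texorpdfstring{$p$}{p}-invariant}

Let $\mathfrak a$ be the real cocharacter space of a maximal split torus of
$G$, and let $W_\p$ be the relative Weyl group. We regard $\mathfrak a$ as a
subspace of the absolute coweight space, with compatible chambers. The double
cosets of $K$ are indexed by the dominant elements of a lattice
$\Lambda\subset\mathfrak a$. Normalize the Cartan projection
$\mu:G\to\Lambda$ so that $\abs{\chi(z)}_\p=\ee^{\chi(\mu(z))}$ for dominant
$z$ in the split torus, and put $\vol K=1$. Let $\varphi_\nu$,
$\nu\in\mathfrak a_{\mathbb C}^*$, be the spherical functions, and let
$\Xi=\varphi_0$. We use the following facts from \cite{Mac,Car}. First,
$\mu(g^{-1})=\iota\mu(g)$ and
\begin{gather}
 \vol(KgK)\asymp\ee^{2\rho(\mu(g))},\qquad
 \norm g_\omega\asymp\ee^{\omega(\mu(g))},\qquad
 \Xi(g)\ll(1+\norm{\mu(g)})^C\ee^{-\rho(\mu(g))},\label{eq:cartan}\\
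 \abs{\varphi_\nu(g)}\leq\Xi(g)\max_{w\in W_\p}
     \ee^{\operatorname{Re}\nu(w\mu(g))}.\label{eq:sph-upper}
\end{gather}
Next, the Satake isomorphism gives, for each dominant $H\in\Lambda$, a
$K$-bi-invariant function $\beta_H$ with spherical transform
\[
 \widehat\beta_H(\nu)=\sum_{w\in W_\p}\ee^{\nu(wH)} .
\]
It is supported where $\mu(g)$ lies in the convex hull of $W_\p H$. Finally,
our choice of $K$ is Macdonald's standard case, in which the Plancherel measure
is a probability measure on $\operatorname{Re}\nu=0$. The inversion formula
and \eqref{eq:sph-upper} then give
\begin{equation}\label{eq:beta-upper}
 \abs{\beta_H^**\beta_H(g)}\leq\abs{W_\p}^2\,\Xi(g),
 \qquad\norm{\beta_H}_2\leq\abs{W_\p}.
\end{equation}

Choose a nonzero $H_j\in\Lambda$ on each extreme ray of the chamber, and put
\[
 \vartheta(\nu)=\max_j\max_{w\in W_\p}
   \frac{\operatorname{Re}\nu(wH_j)}{\rho(H_j)}\geq0 .
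\]
As in \cite{Lut}, an index $j$ attaining the maximum is called
\emph{critical}.

\begin{lemma}\label{lem:turan}
If $j$ is critical for $\nu$, then, uniformly in $\nu$ and $n\geq1$,
\[
 \max_{n<k\leq n+\abs{W_\p}}\abs{\widehat\beta_{kH_j}(\nu)}
 \gg n^{-C}\ee^{n\vartheta(\nu)\rho(H_j)} .
\]
\end{lemma}

\begin{proof}
Tur\'an's second main theorem \cite[Chapter~5]{Mon} states that, if
$\max_{i\leq m}\abs{z_i}=1$, then
$\max_{n<k\leq n+m}\abs{z_1^k+\dots+z_m^k}\gg_m(n+m)^{-m}$. Apply it to the
numbers $\ee^{\nu(wH_j)-\vartheta(\nu)\rho(H_j)}$. The theorem does not require
the $z_i$ to be separated, so the bound is uniform at the walls.
\end{proof}

\begin{lemma}\label{lem:p}
If $\pi$ has spherical function $\varphi_\nu$, then
$\vartheta(\nu)=1-2/p(\pi)$.
\end{lemma}

\begin{proof}
The $H_j$ span the chamber, so \eqref{eq:sph-upper} gives
\begin{equation}\label{eq:theta-upper}
 \abs{\varphi_\nu(g)}\leq\Xi(g)\,\ee^{\vartheta(\nu)\rho(\mu(g))}.
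\end{equation}
By \eqref{eq:cartan}, $\varphi_\nu\in L^p$ whenever $p(1-\vartheta(\nu))>2$.
Conversely, let $\varphi_\nu\in L^p$ with $2\leq p\leq\infty$. H\"older's
inequality and \eqref{eq:beta-upper} give
$\widehat\beta_{kH_j}(\nu)\ll_\nu k^C\ee^{(1-2/p)k\rho(H_j)}$. Letting
$n\to\infty$ in \cref{lem:turan}, we get $\vartheta(\nu)\leq1-2/p$.
\end{proof}

\subsection{The geometric trace bound}

Fix a dominant vector $H$ in the absolute coweight space such that
\begin{equation}\label{eq:H}
 \iota H=H,\qquad\rho(H)=D,\qquad\text{and put }x_i=\omega_i(H).
\end{equation}
Fix also $C_0\geq1$ and compact open subgroups $K_v$, for finite $v\neq\p$,
which are almost all hyperspecial and satisfy $K^\p\subset\prod K_v$. Define
$\Psi=\prod_v\Psi_v$ on $\G(\A)$ by
\[
 \Psi_{v_0}(u)=\mathbf1_{d(u,1)\leq1/T},\qquad
 \Psi_\p(g)=\norm g^{-1}\prod_i\mathbf1_{\norm g_{\omega_i}\leq C_0T^{x_i}},
\]
with $\Psi_v=1$ at the other real places and $\Psi_v=\mathbf1_{K_v}$ at the
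other finite places.

\begin{proposition}\label{prop:trace}
For large $T$,
\[
 \int_{\G(F)\backslash\G(\A)}\sum_{\gamma\in\G(F)}\Psi(x^{-1}\gamma x)\dd x
 \ll_{H,C_0}(\log T)^C .
\]
\end{proposition}

The next two sections prove this. All elements of $\G(F)$ are semisimple. For a
geometric conjugacy class $\cC$, let $I(\cC)$ be the contribution of
$\cC(F)$ to the integral, and call $\cC$ \emph{admissible} if $I(\cC)\neq0$.

An admissible class contains an element $\exp X$ of $U$ with
$\norm X\leq1/T$. For large $T$ its centralizer is therefore a Levi subgroup
$M$ over $\overline F$, whose conjugacy class we call the \emph{type} of $\cC$.
Thus $\dim\cC=2(\abs{\Sigma^+}-\abs{\Sigma_M^+})$. The eigenvalues of
$\gamma\in\cC$ in the representation $\omega_i$ have modulus one at the real
places, are integral at finite $v\neq\p$, and are $O(T^{x_i})$ at $\p$. Put
\[
 \Dis(\cC)=\det(1-\Ad\gamma\mid\mathfrak g/\mathfrak m)\in F^\times .
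\]
Let $S$ be a finite set of places containing $\p$ and the real places. We take
it so large that, outside $S$, the group $K_v$ is hyperspecial, $\norm g=1$ on
$K_v$, and the Killing form is nondegenerate modulo $v$. Let
$\mathfrak n(\cC)$ be the product of the primes outside $S$ which divide
$\Dis(\cC)$. The product formula gives $\Nm\mathfrak n(\cC)\leq T^C$.

\section{A uniform bound for one conjugacy class}\label{sec:one}

The Killing form is nondegenerate on $\mathfrak m^\perp$. Its determinant is an
invariant $F$-rational section $\Omega$ of the square of the canonical bundle
of $\cC$. At each place define a measure on $\cC(F_v)$ by
\[
 \eta_v=\abs{\Dis(\cC)\,\Omega}_v^{1/2},
\]
where $\oo_v$ has volume one for finite $v$. The section $\Dis(\cC)\Omega$ is
an $F^\times$-multiple of the square of a gauge form. By the product formula,
the $\eta_v$ may be used to form Tamagawa measures.

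\subsection{A volume estimate by degree}

Convenient coordinates on $\cC$ exist only over an extension of $F_v$. The
next lemma shows that they still control volumes of $F_v$-points.

\begin{lemma}\label{lem:degree}
Let $L/k$ be a finite extension of $p$-adic fields, and let
$\cC\subset\mathbb A_k^m$ be a smooth closed subvariety of dimension $n$. Let
$\psi:O\to\cC_L$ be an open immersion, where
$O=\{q\neq0\}\subset\mathbb A_L^n$. Suppose that $m$, $[L:k]$, and the degrees
of $q$ and $\psi$ are at most $A$. Then the set
\[
 Y=\{t\in O(L):\psi(t)\in\cC(k),\ \abs{t_i}\leq R_i\text{ for all }i\}
\]
has volume $O_A(R_1\cdots R_n)$ for the measure
$\abs{\mathrm dt_1\wedge\dots\wedge\mathrm dt_n}$ on $\cC(k)$. Here
$\abs{\,\cdot\,}$ extends the normalized absolute value of $k$.
\end{lemma}

\begin{proof}
Dividing $t_i$ by an element of $L$ of largest absolute value at most $R_i$, we
may assume that $R_i=1$. Expand $t_i=\sum_at_{ia}\varepsilon_a$ in a basis of
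$\oo_L$ over $\oo_k$. On $Y$ we have $t_{ia}\in\oo_k$ and
\[
 \abs{\mathrm dt_1\wedge\dots\wedge\mathrm dt_n}
 \leq\sum_{a_1,\dots,a_n}
 \abs{\mathrm dt_{1a_1}\wedge\dots\wedge\mathrm dt_{na_n}} .
\]
By change of variables, the integral of one term is at most the largest number
of nondegenerate points in a fiber of
$(t_{1a_1},\dots,t_{na_n}):Y\to\oo_k^n$. The condition $\psi(t)\in k^m$ is a
system of equations of bounded degree in the $t_{ia}$. Inside the Weil
restriction of $O$, it defines a variety isomorphic to an open subset of
$\cC$. A nondegenerate point of a fiber is thus an isolated solution of a
system of bounded degree, and B\'ezout's inequality bounds the number of these.
\end{proof}

\subsection{The local bound}

\begin{proposition}\label{prop:local}
Uniformly in the finite place $v$, the admissible class $\cC$, and $X\geq1$,
\[
 \int_{\{g\in\cC(F_v):\,\norm g\leq X\}}\norm g^{-1}\dd\eta_v(g)
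 \ll(1+\log X)^C .
\]
\end{proposition}

\begin{proof}
Over an extension $L/F_v$ of bounded degree, $\cC$ contains an element
$\gamma_0$ of the split torus of $\cG$ whose centralizer is a standard Levi
subgroup $M$. Let $M\cN$ be the standard parabolic, $\overline\cN$ the opposite
unipotent radical, and $a=\dim\cN$. The map $\cC\simeq\cG/M\to\cG/M\cN$ has
fiber $\gamma_0\cN$ over the base point. The flag variety is proper and is
covered by the Weyl translates of the big cell. Hence each $g\in\cC(L)$ can be
written as
\[
 g=(w\bar n)\,\gamma_0n\,(w\bar n)^{-1},
 \qquad w\in W,\quad\bar n\in\overline\cN(\oo_L),\quad n\in\cN(L),
\]
and $\norm g=\norm{\gamma_0n}$. It is enough to treat one $w$.

Write $\gamma_0n=u\gamma_0u^{-1}$ with $u\in\cN$. Then
$\Omega=c_M(\mathrm d\bar n\wedge\mathrm du)^2$, where
$c_M\in\mathbb Q^\times$ depends only on $M$, and
$\mathrm dn=\prod_{\alpha}(\alpha(\gamma_0)^{-1}-1)\,\mathrm du$, the product
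being over the roots in $\cN$. The square of this product is
$\pm\rho(\gamma_0)^{-2}\Dis(\cC)$. Therefore
\begin{equation}\label{eq:chart}
 \mathrm d\eta_v\ll\abs{\rho(\gamma_0)}\,
 \abs{\mathrm d\bar n\wedge\mathrm dn}.
\end{equation}

We now make the rank-one substitutions of Gindikin and Karpelevich. Let
$w_1=s_1\cdots s_a$ be a reduced expression of the Weyl element whose inversion
set is the set of roots of $\cN$. Let $\alpha_j$ be the simple root of $s_j$,
and let $p_j(y)$ be the matrix
$\left(\begin{smallmatrix}y&-1\\1&0\end{smallmatrix}\right)$ in the
corresponding $\mathrm{SL}_2$. The formula $nw_1=p_1(y_1)\cdots p_a(y_a)$
defines integral coordinates on $\cN$, with $\mathrm dn=\pm\mathrm dy$. Put
$b_0=\gamma_0$. Given $b_{j-1}$ in the Borel subgroup, write
\[
 b_{j-1}p_j(y_j)=p_j(t_j)b_j',\qquad
 t_j=\alpha_j(b_{j-1})y_j+(\text{a function of }b_{j-1}).
\]
Here $b_j'$ is in the Borel subgroup, and its torus part is the
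$s_j$-conjugate of that of $b_{j-1}$. If $\abs{t_j}\leq1$, then $p_j(t_j)$ is
integral and we put $b_j=b_j'$. Otherwise we use
\[
 p_j(t_j)=\begin{pmatrix}1&0\\1/t_j&1\end{pmatrix}
          \begin{pmatrix}t_j&-1\\0&1/t_j\end{pmatrix}
\]
and let $b_j$ be the second factor times $b_j'$. Since
$s_j\rho=\rho-\alpha_j$, in both cases
\[
 \abs{\rho(b_j)}=\max(1,\abs{t_j})\,
   \abs{\rho(b_{j-1})}\,\abs{\alpha_j(b_{j-1})}^{-1}.
\]
At the end $\gamma_0nw_1\in\cG(\oo_L)b_a$. Acting on a highest weight vector
gives $\norm g\geq\abs{\rho(b_a)}$. Also
$\mathrm dt=\prod_j\alpha_j(b_{j-1})\,\mathrm dy$. With \eqref{eq:chart}, this
yields
\[
 \norm g^{-1}\mathrm d\eta_v\ll
 \frac{\abs{\mathrm d\bar n\wedge\mathrm dt}}{\prod_j\max(1,\abs{t_j})}.
\]

If $\norm g\leq X$, the coordinates of $\gamma_0^{\pm1}$ and the $y_j$ are at
most $X^C$. The recursion uses only integral polynomials, and it inverts $t_j$
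only when $\abs{t_j}>1$. Hence $\abs{t_j}\leq X^C$. For each of the $2^a$
patterns of alternatives, $(\bar n,t)\mapsto g$ is an open immersion of bounded
degree on the set where the inverted $t_j$ are nonzero. Divide the range of
each $\max(1,\abs{t_j})$ into dyadic intervals. There are
$O((1+\log X)^a)$ resulting pieces, and each contributes $O(1)$ by
\cref{lem:degree}.
\end{proof}

\subsection{The mass estimate}

\begin{lemma}\label{lem:artin}
Let $E/\mathbb Q$ be a Galois extension of bounded degree containing $F$. Let
$\chi$ be the character of a rational representation of
$\operatorname{Gal}(E/F)$, of bounded dimension and without invariants. Then
$L(1,\chi)\ll\ell^{\,C}$, where $\ell=\log(3\abs{\operatorname{disc}E})$.
\end{lemma}

\begin{proof}
By Artin induction, a bounded power of $L(s,\chi)$ equals
$\prod\zeta_{E_i}(s)^{n_i}$, with $E_i\subset E$, bounded integers $n_i$, and
$\sum n_i=0$. In a disc $\abs{s-1}\leq c/\ell$, the function $\zeta_E$ has at
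most one zero $s_0$, which is real and simple. The quotients
$\zeta_E/\zeta_{E_i}$ are entire, so the $\zeta_{E_i}$ have no other zero
there. The partial fraction expansions of their logarithmic derivatives give
\[
 \frac{L'}{L}(s,\chi)=\frac{m}{s-s_0}+O(\ell)
 \qquad(1<s\leq1+c/2\ell),
\]
where $m$ is the order of $L(s,\chi)$ at $s_0$, and the term is absent if there
is no such zero. Artin $L$-functions of $E/F$ are holomorphic at a simple zero
of $\zeta_E$ \cite[Theorem~3]{Stark}, so $m\geq0$. Thus
$L(1,\chi)\ll L(1+c/2\ell,\chi)\ll\ell^{\,C}$.
\end{proof}

Let $\tau(\mathfrak n)$ denote the number of divisors of an ideal
$\mathfrak n$.

\begin{proposition}\label{prop:mass}
For every admissible class,
$I(\cC)\ll(\log T)^C\,\tau(\mathfrak n(\cC))^C\,T^{-\dim\cC/2}$.
\end{proposition}

\begin{proof}
The centralizers $M_\gamma$ of the elements $\gamma\in\cC(F)$ are connected,
anisotropic, and inner forms of each other. Let $\chi$ be the character of the
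Galois module $X^*(M_\gamma)$, which has no invariants. Unfolding with Tamagawa
measures gives
\[
 I(\cC)=\sum_{\gamma\in\cC(F)/\G(F)}\operatorname{Tam}(M_\gamma)
   \int_{M_\gamma(\A)\backslash\G(\A)}\Psi(x^{-1}\gamma x)\dd x .
\]
One adelic orbit contains at most $\abs{\ker^1(F,M_\gamma)}$ rational orbits.
The formula for Tamagawa numbers \cite{Sansuc,KoTam} is
\[
 \operatorname{Tam}(M_\gamma)\,\abs{\ker^1(F,M_\gamma)}
 =\abs{(\pi_1(M_\gamma)_{\mathrm{Gal}})_{\mathrm{tors}}} .
\]
Both factors on the left are unchanged by inner twisting. The right side is
bounded, since the Galois group acts through automorphisms of $\Sigma$. Adding
over the adelic orbits in $\cC(\A)$, we obtain
\begin{equation}\label{eq:euler}
 I(\cC)\ll L(1,\chi)\prod_{v\mid\infty}\int\Psi_v\dd\eta_v
   \prod_{v\nmid\infty}\Bigl(L_v(1,\chi)^{-1}\int\Psi_v\dd\eta_v\Bigr),
\end{equation}
with each integral taken over $\cC(F_v)$.

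Suppose $v\notin S$ and $v\nmid\mathfrak n(\cC)$, and let $k_v$ be the residue
field, of order $q_v$. For $\gamma\in\cC(F_v)\cap K_v$, each
$1-\alpha(\gamma)$ is zero or a unit. By \cite[Proposition~7.1]{KoSing}, the
centralizer $M_\gamma$ is then unramified, $M_\gamma\cap K_v$ is hyperspecial,
and $\cC(F_v)\cap K_v$ is a single $K_v$-orbit. Its volume is
\[
 \frac{\abs{\G(k_v)}\,q_v^{-\dim\G}}{\abs{M_\gamma(k_v)}\,q_v^{-\dim M}}
 =L_v(1,\chi)\bigl(1+O(q_v^{-2})\bigr).
\]
These places therefore contribute $O(1)$ to \eqref{eq:euler}. Moreover $\chi$
is unramified at them, so \cref{lem:artin} gives $L(1,\chi)\ll(\log T)^C$.

At the remaining finite places, $L_v(1,\chi)^{-1}\leq2^r$. By
\cref{prop:local}, the integral is $O((\log T)^C)$ at $\p$ and is uniformly
bounded elsewhere. At a real place, $\cC(F_v)$ is one class of a compact group,
of volume $O(\abs{\Dis(\cC)}_v^{1/2})$. This is always $O(1)$, and it is
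$O(T^{-\dim\cC/2})$ at $v_0$.
\end{proof}

\section{Conjugacy classes near the identity}\label{sec:count}

For each $i$, let $\chi_i$ be either the fundamental character or the orbit sum
of $\omega_i$, with the same choice along Galois orbits. The $\chi_i$ are
affine coordinates on the space of semisimple classes
\cite[VI, \S3.4]{Bou}, and $\abs{\chi_i}_\p\ll T^{x_i}$ on admissible classes.
The coordinates $f_k$ below are $F$-rational linear combinations of the
$\chi_i$ with algebraic integer coefficients.

\begin{proposition}\label{prop:coords}
There are coordinates $f_1,\dots,f_r$ and numbers $\xi_k,d_k$ such that the
differences $y_k=\xi_k-d_k$ are positive, $\sum y_k=\abs{\Sigma^+}$, and the
following hold.
\begin{enumerate}
\item[(a)] If $f_1,\dots,f_{k-1}$ agree on two admissible classes $\cC,\cC'$,
then
\[
 \abs{f_k(\cC)-f_k(\cC')}_\p\ll T^{\xi_k},\qquad
 \abs{f_k(\cC)-f_k(\cC')}_{v_0}\ll T^{-d_k}.
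\]
\item[(b)] Let $M$ be the type of an admissible class and let $s$ be the
dimension of its center. There is $l\geq s$ such that $f_1,\dots,f_l$ determine
an admissible class of type $M$ up to $O(1)$ choices, and
\begin{equation}\label{eq:budget}
 \sum_{k\in J}y_k\leq\abs{\Sigma^+}-\abs{\Sigma_M^+}
 \qquad(J\subset\{1,\dots,l\},\ \abs J=s).
\end{equation}
\end{enumerate}
\end{proposition}

In every case, the \emph{sizes} $\xi_k$ will be a permutation of the $x_i$, and
the $d_k$ a permutation of the degrees of $W$. Thus
$\sum y_k=D-\abs{\Sigma^+}-r=\abs{\Sigma^+}$. Part (b) is immediate for $s=0$
and $s=r$, so we assume $0<s<r$. Let $L_m$ be the largest number of positive
roots in a Levi subsystem of rank $m$; then $\abs{\Sigma_M^+}\leq L_{r-s}$.

The vectors satisfying \eqref{eq:H} form a simplex, whose vertices are
multiples of the $\omega_j^\vee+\iota\omega_j^\vee$. Linear inequalities for
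the $x_i$ need only be checked at these vertices. Except for triality forms,
the Galois group acts on the Dynkin diagram through a field $F(\sqrt b)$ with
$b\in\oo_F$, possibly equal to $F$.

\subsection{The classical types}

\emph{Type $A_{n-1}$, $n\geq3$.} Let $e_k$ be the elementary symmetric
functions of the eigenvalues. We take
\[
 e_1+e_{n-1},\quad\sqrt b\,(e_1-e_{n-1}),\quad
 e_2+e_{n-2},\quad\sqrt b\,(e_2-e_{n-2}),\quad\dots,
\]
ending with $e_{n/2}$ if $n$ is even, and put $d_k=k+1$. Since $\iota H=H$, we
have $x_k=x_{n-k}$, and the sizes are $x_1\leq x_1\leq x_2\leq x_2\leq\cdots$.
At the vertex $j\leq n/2$, and for $k\leq n/2$,
\[
 x_k=\frac{D\min(k,j)}{j(n-j)}\geq\min\{n+1,\,4k(1-n^{-2})\}.
\]
This exceeds $2k+1$ for $k<n/2$ and exceeds $2k$ for $k=n/2$. So all $y_k>0$.

Let $Q(z)$ be the difference of the characteristic polynomials of $\cC$ and
$\cC'$. At $v_0$, its coefficient of $(z-1)^i$ is $O(T^{i-n})$. If the first
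$2j$ coordinates agree, then $Q/z^{j+1}$ is a polynomial of degree at most
$n-2j-2$ whose Taylor coefficients at $1$ obey the same bounds. Hence
\[
 Q(z)=c\,z^{j+1}(z-1)^{n-2j-2}+O(T^{-2j-3}),\qquad c=O(T^{-2j-2}),
\]
coefficientwise. The main term changes $e_{j+1}$ and $e_{n-j-1}$ by the same
amount. This proves (a).

For (b), take $l=s$. A class of type $M$ has $s+1$ distinct eigenvalues $z_i$,
with fixed multiplicities $m_i$. Consider the determinant and the first $s$
coordinates as functions of the $\log z_i$, and replace the $e_k$ by power sums
using Newton's identities. Up to nonzero factors, the rows of the Jacobian are
$(m_iz_i^k)_i$ for $\abs k\leq j=\lfloor s/2\rfloor$. If $s$ is odd there is
one more row, $(m_i(z_i^{j+1}-z_i^{-j-1}))_i$. The Jacobian is a nonzero
multiple of the Vandermonde determinant, times $1+\prod z_i^{-1}$ when $s$ is
odd. It does not vanish when the $z_i$ are distinct and near $1$. Admissible
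classes are thus isolated solutions of the equations fixing $f_1,\dots,f_s$,
and B\'ezout's inequality bounds their number. Finally, the sizes are in
increasing order and have mean $h+1$, so
\begin{equation}\label{eq:mean}
 \sum_{k\leq s}y_k\leq\sum_{k\leq s}(h+1-d_k)=\abs{\Sigma^+}-L_{r-s},
\end{equation}
where $L_m=m(m+1)/2$.

\medskip\noindent
\emph{Types $B_n$ $(n\geq3)$, $C_n$ $(n\geq1)$ and $D_n$ $(n\geq4)$.} Let
$z_i^{\pm1}$, $1\leq i\leq n$, be the paired eigenvalues in the standard
representation. Put $u_i=z_i+z_i^{-1}$ and $P(u)=\prod(u-u_i)$, and let $e_k$
now be the elementary symmetric functions of the $u_i$. In type $B$, let
$\mathsf s$ be the spin character. In type $D$, put
\[
 \mathsf s=\chi_{n-1}+\chi_n,\qquad\mathsf t=\sqrt b\,(\chi_{n-1}-\chi_n).
\]
Then $\mathsf s^2=\pm P(-2)$ and $\mathsf t^2=\pm bP(2)$. We order the
coordinates as follows.
\begin{itemize}
\item In type $C$: $e_1,\dots,e_n$, with sizes $x_k$ and $d_k=2k$.
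\item In type $B$: $e_1,\dots,e_{n-1}$, with $\mathsf s$ (of size $x_n$)
inserted so that the sizes increase. Again $d_k=2k$.
\item In type $D$: first $e_1,\dots,e_{n-3}$, with $\mathsf s$ (of size
$\max(x_{n-1},x_n)$) inserted so that the sizes increase, and $d_k=2k$. Then
$\mathsf t$, with size $\min(x_{n-1},x_n)$ and $d_{n-1}=n$. Last comes
$e_{n-2}$, with size $x_{n-2}$ and $d_n=2n-2$.
\end{itemize}
The $\p$-adic part of (a) is clear, once we note that fixing $\mathsf s$ makes
the variations of $\chi_{n-1}$ and $\chi_n$ opposite. At $v_0$ we have
$\mathsf t\ll T^{-n}$. If $e_1,\dots,e_j$ agree, the two polynomials $P$ differ
by
\[
 Q(u)=\sum_{i>j}c_i(u-2)^{n-i},\qquad c_i=O(T^{-2i}).
\]
Since $\mathsf s$ is close to $2^n$, both $e_{j+1}$ and $\mathsf s$ vary by
$O(T^{-2j-2})$. If $\mathsf s$ also agrees, then $Q(-2)=0$, which forces
$c_{j+1}=O(T^{-2j-4})$. This proves (a).

Put $\kappa=2n,\,2n+1,\,2n-1$ in types $B,C,D$ respectively. Each vertex is a
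multiple of a vector $(1^j,0^{n-j})$, up to the last sign in type $D$. There
the size of $e_k$ is
\[
 x_k=\frac{2D\min(k,j)}{j(\kappa-j)}
 \geq\min\Bigl\{\frac{2D}{\kappa-1},\frac{8Dk}{\kappa^2}\Bigr\}.
\]
In type $C$ this exceeds $2k$. In types $B$ and $D$ it exceeds $2k+2$, so $y_k$
remains positive after $\mathsf s$ is inserted; if $\mathsf s$ comes first, use
that its size is at least half that of every $e_k$. In type $D$ the bound also
gives $x_{n-2}>2n+1$. Dominance of $H$ gives
$x_{n-2}/2\leq x_{n-1},x_n\leq x_{n-2}$. Hence $\mathsf t$ has size greater
than $n$, so $y_{n-1}>0$, and $y_n>3$.

For (b), take $l=s$. The polynomial $P$ determines the class up to $O(1)$
choices. It has $s'\leq s$ distinct roots other than $2$, and we fix their
multiplicities. The first $s'$ coordinates include $\mathsf t$ only in type $D$
with $s'=s=n-1$, and then $P(2)\neq0$. Differentiate the power sums,
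$\log\mathsf s^2$ and $\log\mathsf t^2$ with respect to the $s'$ roots. Up to
nonzero factors, the rows of the Jacobian are the values at these roots of
\[
 1,u,\dots,u^{j-1},\quad\text{and possibly}\quad(u+2)^{-1},\ (u-2)^{-1}.
\]
A nontrivial combination of these $s'$ functions has numerator of degree less
than $s'$. So the Jacobian is nonzero, and B\'ezout's inequality applies as
before.

In types $B$ and $C$, \eqref{eq:mean} holds with $L_m=m^2$. In type $D$, put
$m=n-s$. If $m\leq2$, then $L_m\leq3<y_n$, which gives \eqref{eq:budget}. If
$m\geq3$, then $L_m=m(m-1)$. The $n-1$ coordinates other than $\mathsf t$ are
in order of increasing size, and their mean size is less than
$(D-n)/(n-1)=2n$. Hence
\[
 \sum_{k\leq s}y_k\leq2ns-s(s+1)=\abs{\Sigma^+}-L_m .
\]

\medskip\noindent
\emph{Triality forms of $D_4$.} Take $f_1=\chi_1+\chi_3+\chi_4$. Let $f_2,f_3$
be an $F$-rational basis for the span of the differences of these three
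characters, and let $f_4=e_2$. The differences vanish to order four at the
identity, so the argument above gives $d_k=2,4,4,6$. By Gaussian elimination,
starting with the character of largest size, the $\p$-adic part of (a) holds
with $\xi_1,\xi_2,\xi_3$ equal to $x_1,x_3,x_4$ in some order. These exceed
$4$, and $y_4=x_2-6>3$.

By the argument for type $D_4$ above, $f_1,f_2,f_3$ determine a singular class
up to $O(1)$ choices, so we take $l=3$. The type of an $F$-rational class is
stable under triality. Hence $\Sigma_M$ is $A_1$, $A_2$ or $A_1^3$, and
$\abs{\Sigma_M^+}\leq3<y_4$. This gives \eqref{eq:budget}.

\subsection{The exceptional types}

Here we take $l=r$. The coordinates are the $\chi_i$, in the order shown in the
table below. In type $E_6$, the symbols $i{+}j$ and $i{-}j$ stand for
$\chi_i+\chi_j$ and $\sqrt b\,(\chi_i-\chi_j)$. The order of the nodes after a
semicolon is left unspecified. The bounds on the sizes are obtained by
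evaluating the $\omega_i$ at the vertices of the simplex, that is, from the
inverse Cartan matrices in \cite{Bou}.
\[
\begin{array}{c|l|l|l}
 &\text{nodes}&\text{lower bounds for the sizes}&d_1,\dots,d_r\\\hline
 G_2&1,2&4.6,\ 8.4&2,6\\
 F_4&4,1,3,2&6.5,\ 9.4,\ 13,\ 18.9&2,6,8,12\\
 E_6&1{+}6,\,1{-}6,\,2,\,3{+}5,\,3{-}5,\,4
    &7,\ 7,\ 9.7,\ 14.1,\ 14.1,\ 19.5&2,5,6,8,9,12\\
 E_7&7,1,2,6;\ 3,5,4&7.8,\ 9.8,\ 14.7,\ 15.6;\ 19.7,\ 23.4,\ 29.5
    &2,6,8,10;\ 12,14,18\\
 E_8&8,1,7,2;\ 6,3,5,4&10.7,\ 17.1,\ 21.5,\ 25.6;\ 32.3,\ 34.2,\ 42.7,\ 51.3
    &2,8,12,14;\ 18,20,24,30
\end{array}
\]

Let $q_1,\dots,q_r$ be basic $W$-invariants of degrees $d_1<\dots<d_r$. Near
$X=0$, the $f_k(\exp X)$ are analytic functions of the $q_j(X)$, with
invertible Jacobian matrix $\mathsf A$ at the origin. On admissible classes
$q_j\ll T^{-d_j}$. Thus the variations between two such classes satisfy
$\Delta f=(\mathsf A+O(T^{-2}))\Delta q$. Suppose that the leading principal
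minor of $\mathsf A$ of order $k-1$ is nonzero and that
$\Delta f_1=\dots=\Delta f_{k-1}=0$. Solving for
$\Delta q_1,\dots,\Delta q_{k-1}$ gives $\Delta f_k\ll T^{-d_k}$. So (a) holds
if all leading principal minors are nonzero. Since $\mathsf A$ is invertible,
the rows after a semicolon can be ordered to achieve this, once it is known for
the earlier rows. In type $G_2$ it holds because the Dynkin index is nonzero.

The entries of $\mathsf A$ are the generalized indices $I_d$ of \cite{RSV}:
they are the degree $d$ Taylor terms of the characters, modulo products of
invariants. With each column scaled to begin with $1$, the leading blocks for
$F_4$, $E_7$ and $E_8$ are
\[
 \begin{pmatrix}1&1&1\\3&-7&17\\21&1&-119\end{pmatrix},\quad
 \begin{pmatrix}1&1&1&1\\3&-2&10&-2\\30&-10&-82&230\\54&24&-72&-456
 \end{pmatrix},\quad
 \begin{pmatrix}1&1&1&1\\18&-24&216&-528\\84&252&-3348&-4284\\
 288&-1728&9792&131328\end{pmatrix}.
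\]
We use characters for $F_4$ and $E_7$, and orbit sums for $E_8$. The Gaussian
pivots are $(1,-10,-168)$, $(1,-5,-168,-720)$ and $(1,-42,-2640,157248)$, all
nonzero.

The entries can be checked as follows. The index is additive, and
\begin{gather*}
 I_d(V\otimes V')=\dim V\,I_d(V')+\dim V'\,I_d(V),\qquad
 I_d(\wedge^2V)=(\dim V-2^{d-1})I_d(V),\\
 I_d(\wedge^3V)=\Bigl(\tbinom{\dim V}2-2^{d-1}\dim V+3^{d-1}\Bigr)I_d(V).
\end{gather*}
For $\mathrm{Spin}(2n+1)$ and even $d\leq2n$, normalize the vector
representation to have index $1$. The expansion of $\log\cosh$ shows that the
spin representation $\mathsf S$ has index
$\frac12\dim\mathsf S\,(2^d-1)B_d/d$, where $B_d$ is the Bernoulli number. Let
$\mathsf V$ be the vector representation, with a trivial summand added for
$E_7$ and $E_8$. Restriction to $\mathrm{Spin}(9)\subset F_4$ and
$\mathrm{Spin}(11)\subset E_7$ gives the first two matrices, through
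\begin{gather*}
 26=1+\mathsf V+\mathsf S,\qquad52=\wedge^2\mathsf V+\mathsf S,\qquad
 273=\wedge^226-52,\\
 56=2\mathsf V+\mathsf S,\quad133=\wedge^2\mathsf V+2\mathsf S+3,\quad
 912=2\mathsf V+2\wedge^3\mathsf V+\mathsf V\otimes\mathsf S+2\mathsf S,\quad
 1539=\wedge^256-1 .
\end{gather*}
For $\mathrm{Spin}(15)\subset E_8$, the identity
$248=\wedge^2\mathsf V+\mathsf S$ shows that the first row has no zero entry.
The $E_8$ lattice vectors of norms $2,4,6,8$ form the orbits of $\omega_8$,
$\omega_1$, $\omega_7$, and $\omega_2$ together with $2\omega_8$. Their sizes
give the first column. For $d=8,12,14$, the index of a shell is proportional to
the sum over it of the invariant harmonic polynomial of degree $d$. These sums
are the coefficients of a cusp form of level one and weight $d+4$, and such a
form is unique up to scale. The last three columns therefore list the first
four coefficients of the normalized cusp forms of weights $12,16,18$, with
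$2^d$ subtracted from the fourth.

In type $E_6$, the matrix $\mathsf A$ splits into blocks of even and odd
degree. The leading minors of the even block are nonzero by restriction to
$F_4$, since $27=26+1$, $78=52+26$ and $351=273+52+26$. The odd block is
invertible of order two. Its first entry is nonzero because $\chi_1-\chi_6$
restricts on $\mathrm{Spin}(10)$ to the difference of the half-spin characters.
This completes the proof of (a).

For (b), we must show that any $m$ of the $y_k$ add up to at least $L_m$. The
table gives the following lower bounds for the $y_k$, arranged in increasing
order. They hold for any ordering after the semicolons.
\[
\begin{array}{c|l|l}
 &\text{lower bounds for the }y_k&L_1,\dots,L_{r-1}\\\hline
 G_2&2.4,\ 2.6&1\\
 F_4&3.4,\ 4.5,\ 5,\ 6.9&1,4,9\\
 E_6&2,\ 3.7,\ 5,\ 5.1,\ 6.1,\ 7.5&1,3,6,12,20\\
 E_7&1.7,\ 3.8,\text{ and }5.6\text{ for the rest}&1,3,6,12,20,36\\
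 E_8&2.3,\text{ and }8.3\text{ for the rest}&1,3,6,12,20,36,63
\end{array}
\]
Partial sums settle every case except $m=r-1$ in types $E_7$ and $E_8$. There
we need each $y_k$ to be at most $63-36=27$, respectively $120-63=57$. In type
$E_7$, the first four sizes are less than $21$, while the others are less than
$34$ and have $d_k\geq12$. In type $E_8$, all sizes are less than $56$. This
proves \cref{prop:coords}.\qed

\subsection{The sum over classes}

\begin{proof}[Proof of \cref{prop:trace}]
Fix a type $M$ and put $e=\abs{\Sigma^+}-\abs{\Sigma_M^+}$. By
\cref{prop:mass}, it is enough to prove
\begin{equation}\label{eq:divisor-sum}
 \sum_{\cC\text{ admissible of type }M}\tau(\mathfrak n(\cC))^C
 \ll T^e(\log T)^{C'} .
\end{equation}
If $s=0$, only the identity occurs, so let $s\geq1$. The classes in the sum lie
on a fixed $F$-variety $Y$ of pure dimension $s$: take the closure of the image
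of the connected center of $M$, together with its Galois conjugates. On these
classes $\Dis(\cC)$ is the value of a fixed polynomial $R$ in the $f_k$, namely
the coefficient of $t^{\dim M}$ in $\det(t+1-\Ad\gamma)$. This polynomial does
not vanish identically on any component of $Y$. Hence, for all but finitely
many primes $\mathfrak l$, the reduction of $Y\cap\{R=0\}$ has
$O(\Nm\mathfrak l^{s-1})$ points. We add the exceptional primes to $S$, which
changes $\tau(\mathfrak n(\cC))$ by a bounded factor.

Let $\delta_0=\min y_k$, and let $\mathfrak d$ be a squarefree ideal prime to
$S$ with $\Nm\mathfrak d\leq T^{\delta_0}$. We count the classes with
prescribed $f_1,\dots,f_r$ modulo $\mathfrak d$. The values of $f_k$ are
integral away from $\p$ and bounded at the real places. Given
$f_1,\dots,f_{k-1}$, part (a) of \cref{prop:coords} and the product formula
show that distinct values of $f_k$ are at distance
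$\gg\Nm\mathfrak d\,T^{-\xi_k}$ at $v_0$. They lie in an interval of length
$O(T^{-d_k})$, so there are $O(T^{y_k}/\Nm\mathfrak d)$ of them.

Project $Y$ to the first $l$ coordinates, and fix these one at a time. On each
irreducible component of the current fiber, either the next coordinate is
constant or fixing it lowers the dimension. The number and degrees of the
components stay bounded by B\'ezout's inequality. The second alternative occurs
at most $s$ times. By part (b), the number of classes with the prescribed
residues is therefore
\[
 \ll\max_{J\subset\{1,\dots,l\},\ \abs J=s}\
   \prod_{k\in J}\frac{T^{y_k}}{\Nm\mathfrak d}
 \leq\frac{T^e}{\Nm\mathfrak d^{\,s}} .
\]
Summing over the residues with $R\equiv0$, we see that
$O(\tau(\mathfrak d)^CT^e/\Nm\mathfrak d)$ classes satisfy
$\mathfrak d\mid\mathfrak n(\cC)$.

We finish with the divisor argument of van der Corput and Landreau \cite{Lan}.
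Fix an integer $m$ with $\Nm\mathfrak n(\cC)\leq T^{m\delta_0}$ for all $\cC$.
If $\mathfrak n(\cC)$ has $w$ prime factors, let $\mathfrak d$ be the product
of the $\lfloor w/m\rfloor$ smallest. Then $\Nm\mathfrak d\leq T^{\delta_0}$
and $\tau(\mathfrak n(\cC))\leq2^m\tau(\mathfrak d)^m$. So the left side of
\eqref{eq:divisor-sum} is
\[
 \ll T^e\sum_{\Nm\mathfrak d\leq T^{\delta_0}}
   \frac{\tau(\mathfrak d)^C}{\Nm\mathfrak d}\ll T^e(\log T)^{C'} .\qedhere
\]
\end{proof}

\section{Positive kernels}

Let $T$ be large. For each extreme ray, let $n_j$ be the largest integer with
$2(n_j+\abs{W_\p})\rho(H_j)\leq D\log T$, and define
\[
 \Phi_j=\sum_{n_j<k\leq n_j+\abs{W_\p}}\beta_{kH_j}^**\beta_{kH_j},
 \qquad\Phi=\sum_j\Phi_j .
\]

\begin{lemma}\label{lem:kernel}
For every $\pi$,
\[
 \widehat\Phi(\pi)\gg(\log T)^{-C}\,T^{D(1-2/p(\pi))}.
\]
Moreover $\abs{\Phi_j}\ll(\log T)^C\Psi_\p$, where $\Psi_\p$ is formed with a
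fixed $C_0$ and with the vector $H=D(H_j+\iota H_j)/2\rho(H_j)$, which
satisfies \eqref{eq:H}.
\end{lemma}

\begin{proof}
Each summand of $\Phi$ acts on $\pi^K$ by
$\abs{\widehat\beta_{kH_j}(\nu)}^2\geq0$. Keep only a critical index and apply
\cref{lem:turan,lem:p}. This gives the lower bound.

An element in the support of $\Phi_j$ has the form $g_1^{-1}g_2$, where
$\mu(g_1)$ and $\mu(g_2)$ lie in the convex hull of $W_\p kH_j$. By
\eqref{eq:cartan},
\[
 \norm{g_1^{-1}g_2}_{\omega_i}\ll\ee^{k\omega_i(\iota H_j+H_j)}
 \leq T^{\omega_i(H)} .
\]
On this set, \eqref{eq:beta-upper} and \eqref{eq:cartan} give
$\abs{\Phi_j(g)}\ll\Xi(g)\ll(\log T)^C\norm g^{-1}$.
\end{proof}

On $U$ we use a smooth nonnegative bump function $\phi_\epsilon$ of
$d(u,1)/\epsilon$, with integral one and support in the ball of radius
$\epsilon$. It is central and is $O(\epsilon^{-D})$. It acts on $V_\lambda$ by
a real scalar satisfying
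\begin{equation}\label{eq:bump}
 \abs{\widehat\phi_\epsilon(\lambda)-1}\leq\epsilon\norm\lambda,
 \qquad
 \widehat\phi_\epsilon(\lambda)\ll_A(1+\epsilon\norm\lambda)^{-A}.
\end{equation}
Here $\norm\lambda$ is the norm dual to the metric. The second bound follows by
applying powers of the Casimir operator.

\section{Proofs of the main theorems}

Put $\mathcal X=\Gamma\backslash(U\times G)$.

\begin{proof}[Proof of \cref{thm:density}]
Only finitely many $\pi$ occur with each $\lambda$, so we may assume that $T$
is large. Let $\phi=\phi_{1/2T}$ and $f=(\phi*\phi)\otimes\Phi$. The trace of
$f$ on $L^2(\mathcal X)$ is
\[
 \sum_{\lambda,\pi}m(\lambda,\pi)\dim V_\lambda\,
   \widehat\phi(\lambda)^2\,\widehat\Phi(\pi)
 =\int_{\mathcal X}\sum_{\gamma\in\Gamma}f(x^{-1}\gamma x)\dd x .
\]
All terms on the left are nonnegative. By \eqref{eq:bump} and
\cref{lem:kernel}, their sum is at least a constant times $T^D(\log T)^{-C}$
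times the left side of \eqref{eq:density}.

On the right, $\phi*\phi\ll T^D\Psi_{v_0}$. By strong approximation,
$\mathcal X$ is the quotient of $\G(F)\backslash\G(\A)$ by $K^\p$ and the
compact groups at the real places other than $v_0$. \Cref{lem:kernel} and
\cref{prop:trace}, applied once for each extreme ray, therefore bound the right
side by $O(T^D(\log T)^C)$. This proves \eqref{eq:density}.
\end{proof}

\begin{remark}\label{rem:gap}
The theorem supplies its own spectral gap, by the multiplicity argument of
\cite{SX}. If $m(\lambda,\pi)>0$ and $\norm\lambda\geq2$, then
\[
 \norm\lambda\ll\dim V_\lambda
 \ll\norm\lambda^{2D/p(\pi)}(\log\norm\lambda)^C .
\]
So $p(\pi)\leq4D$ for large $\lambda$. The remaining weights involve finitely
many $\pi$, and a nontrivial $\pi$ has $p(\pi)<\infty$
\cite[Chapter~XI, 3.6]{BW}. Since $\Gamma$ is dense in $U$, the trivial $\pi$
occurs only in the constants. Thus there is $p_0<\infty$ with $p(\pi)\leq p_0$
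on their orthogonal complement. If $\lambda\to\infty$ in a closed cone of
regular weights, the same inequality gives $\limsup p(\pi)\leq4+4/h$.
\end{remark}

\begin{proof}[Proof of \cref{thm:cover}]
We may assume that $\epsilon$ is small and $N\epsilon^D\geq1$. Let
$f=\phi_\epsilon\otimes\mathbf1_B/N$ and
$k(x)=\sum_{\gamma\in\Gamma}f(x^{-1}\gamma)$. The function $k$ has integral one
on $\mathcal X$. It vanishes on $\{u\}\times K$ whenever
$d(u,\Gamma\cap B)>\epsilon$. The map $U\times K\to\mathcal X$ has finite
fibers of constant size, so the volume to be estimated is
\[
 \ll\norm{k-1/\vol\mathcal X}_{L^2(\mathcal X)}^2 .
\]

Let $(\psi_i)$ be an orthonormal basis of the $K$-fixed vectors in the
$V_\lambda\otimes\pi$-isotypic space. The function $\sum\abs{\psi_i}^2$ is
invariant under $U\times K$, whose orbits are open. Its value at the identity
is therefore $O(m(\lambda,\pi)\dim V_\lambda)$. The set $B$ consists of
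$O((\log N)^C)$ double cosets, each of volume at most $N$. So
\eqref{eq:cartan}, \eqref{eq:theta-upper} and \cref{lem:p} show that
$\mathbf1_B/N$ acts on $\pi^K$ by $O((\log N)^CN^{-1/p(\pi)})$. Parseval's
formula now gives
\[
 \norm{k-1/\vol\mathcal X}^2\ll(\log N)^C
 \sum_{\lambda}\sum_{\pi\neq1}m(\lambda,\pi)\dim V_\lambda\,
 \widehat\phi_\epsilon(\lambda)^2N^{-2/p(\pi)} .
\]
Put $T_i=2^i/\epsilon$ for $i\geq0$. By \cref{rem:gap}, each $\pi$ in the sum
satisfies
\[
 N^{-2/p(\pi)}\leq2^{iD}(N\epsilon^D)^{-2/p_0}\,T_i^{-2D/p(\pi)} .
\]
Split the sum into the ranges $\norm\lambda\leq T_0$ and
$T_{i-1}<\norm\lambda\leq T_i$, and apply \eqref{eq:density} in each. The rapid
decay in \eqref{eq:bump} makes the sum over $i$ converge. This proves the
estimate with $\delta=2/p_0$.

For the last assertion, the covered set $E$ has measure greater than $1/2$.
Thus $E$ meets $uE^{-1}$ for every $u\in U$, and so $U=E\cdot E$.
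\end{proof}

\begin{proof}[Proof of \cref{cor:dioph}]
Let $B_Q$ be the union of the double cosets on which
$\norm{\sigma(g)}_\p\leq Q$, and put $N_Q=\abs{B_Q/K}$. Up to a bounded error,
$\log\norm{\sigma(g)}_\p$ is a positive homogeneous function of $\mu(g)$. Hence
$\log N_Q\asymp\log Q$. Moving $\mu(g)$ a bounded distance towards the origin
shows, by \eqref{eq:cartan}, that $N_{cQ}\ll_cN_Q$ for fixed $c>1$ and large
$Q$. Since $\Gamma_Q\subset B_{cQ}$ for some fixed $c$, we get
$\abs{\Gamma_Q}\ll N_Q$.

Apply \cref{thm:cover} to $B_Q$ for $Q=2^i$. The exceptional sets have measure
$O(i^{-2})$, so the Borel--Cantelli lemma gives the claim along this sequence.
The doubling bound for $N_Q$ extends it to all $Q$, after increasing $A$.
\end{proof}

\end{document}
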